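\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\let\ge=\geqslant
\let\le=\leqslant
\newcommand{\len}[1]{\Vert#1\Vert}
\newcommand{\clen}[1]{\Vert#1\Vert_{\mathrm{conj}}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\ov}{\overline}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Combinatorics of geodesic braid words in the dual generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{braid group; Birman--Ko--Lee generators; growth series; shortest word problem; noncrossing partition}
\subjclass{20F36, 05A15, 20F10}

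\begin{abstract}
We study the length of braids with respect to the Birman--Ko--Lee generators. For every number of strands, we prove that the geodesic words form a regular language and that the spherical and geodesic growth series are rational. We also prove that a shortest word for a braid, or for its conjugacy class, can be found in time polynomial in both the length of the input and the number of strands. The method is to view words as surfaces and to compare disjoint surfaces by means of noncrossing permutations.
\end{abstract}

\maketitle

Once a generating set of the braid group~$B_n$ is chosen, one wants to know how many braids have a given length, and how to find a shortest expression of a given braid. Dehornoy~\cite{Deh} lists the first problem as the basic counting question about braids. He studies it when the generators are the simple braids, and he mentions the dual presentation of Birman, Ko and Lee~\cite{BKL} as another case to be investigated.

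The counting problem is well understood in two situations. In the positive braid monoids, equivalent words have the same length and the growth series are explicit rational functions, see~\cite{AlN}. When all simple braids are taken as generators, the Garside normal form provides geodesics, so the growth series of the group is rational~\cite{Cha}; the corresponding matrices are studied in~\cite{Deh, HNT, BiD}.

For the group with its usual generators, the normal form is no longer geodesic. In the case of the Artin generators, Sabalka~\cite{Sab} found the growth series of~$B_3$, and Paterson and Razborov~\cite{PaR} proved that recognizing shortest words is co-NP-complete when $n$ is part of the input. Birman and Brendle~\cite{BiB} ask whether that proof can be adapted to the dual generators. For the dual generators, the shortest word problem was solved by Xu~\cite{Xu} for $n=3$ and by Kang, Ko and Lee~\cite{KKL} for $n=4$. Fromentin~\cite{Fro} conjectured rational expressions for the spherical growth series in these two cases, on the basis of computer experiments. To our knowledge, neither a polynomial algorithm nor a rationality result was known for any $n\ge5$.

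Here we settle both problems for the dual generators and all~$n$. When $n$ is fixed, the geodesic words form a regular language, and the number of braids of length~$\ell$ and the number of geodesic words of length~$\ell$ have rational generating functions, given by explicit matrices (Proposition~\ref{P:Rational}). When $n$ varies, a shortest word equivalent to a given word of length~$\ell$ can be computed in time polynomial in $n$ and~$\ell$, and so can a shortest word in its conjugacy class (Proposition~\ref{P:Poly}). Thus the theorem of Paterson and Razborov has no dual counterpart, unless $\mathrm P=\mathrm{NP}$. We also find that the stable length of a braid is the minimal length of its conjugates, hence an integer (Corollary~\ref{C:Stable}).

Our tools come from the topology of $3$-manifolds. The correspondence between words in the dual generators and surfaces goes back to Bennequin~\cite{Ben} and Rudolph~\cite{Rud}. We apply to it the cut-and-paste argument that Scharlemann and Thompson~\cite{ScT} and Kakimizu~\cite{Kak} used for Seifert surfaces. It shows that a word that can be shortened at all can be shortened by a disjoint surface, and such surfaces are described by sequences of noncrossing permutations. Rationality then follows by the method of Cannon~\cite{Can} and of Neumann and Shapiro~\cite{NeS}. As there are exponentially many noncrossing permutations, the uniform algorithm needs a further step. We use a linear program modelled on Calegari's computation of stable commutator length~\cite{Cal}, and we deduce its exactness from a theorem of Gabai~\cite{Gab}. That theorem is not needed for the results with $n$ fixed.

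Section~\ref{S:Back} translates words into surfaces. In Section~\ref{S:Disj} we characterize geodesic words. The matrices and the growth series are the subject of Section~\ref{S:Mat}, and Section~\ref{S:Vary} deals with a variable number of strands.

\section{Background on words and surfaces}
\label{S:Back}

Throughout, $n\ge2$. Let $D$ be the closed unit disk, and put $\zeta^\theta=\exp(2\pi\sqrt{-1}\,\theta/n)$. Let $\Sigma$ be obtained from~$D$ by removing $n$ small open disks, the \emph{holes}, centred at the points~$\zeta^k/2$. We view $B_n$ as the group of isotopy classes of homeomorphisms of~$\Sigma$ that fix $\partial D$ pointwise. The holes may be permuted and may rotate.

\subsection{The dual generators}

For $1\le i<j\le n$, the dual generator~$a_{i,j}$ is the counterclockwise half-twist along the segment that joins the $i$th and $j$th holes. A \emph{letter} is one of the~$a_{i,j}^{\pm1}$, and all words are words in these letters. We write $|u|$ for the length of a word~$u$, and we use the same symbol for a word and for the braid it represents.

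For a braid~$\beta$, let $\len\beta$ be the least length of a word representing~$\beta$, and let $\clen\beta$ be the minimum of $\len{\alpha^{-1}\beta\alpha}$ for $\alpha$ in~$B_n$. A word~$u$ is \emph{geodesic} if $|u|=\len u$. Every letter~$x$ has exponent sum~$\pm1$, so $\len{\beta x}=\len\beta\pm1$.

Let $\delta$ be the braid that turns the ring of holes counterclockwise through the angle~$2\pi/n$. Conjugation by~$\delta$ shifts the indices of the generators, hence it preserves length.

\begin{defi}
A \emph{fan} consists of $n$ disjoint arcs properly embedded in~$\Sigma$, the $k$th of which goes from~$\zeta^k$ to the boundary of a hole, each hole being reached once. The fan made of radial segments is denoted~$A$. The \emph{front} side of an arc is the one that faces the counterclockwise direction at~$\partial D$, and the other side is its \emph{back} side.
\end{defi}

A \emph{bridge} is an arc in the complement of a fan that joins the front sides of two different arcs of the fan, or their back sides. Surgery along a bridge gives a new fan, in which the two arcs have exchanged their holes. We call this a front or a back \emph{saddle move}.

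\begin{lemm} \label{L:Fan}
The map $\beta\mapsto\beta A$ is a bijection from~$B_n$ to the isotopy classes of fans. The front saddle move on the $i$th and $j$th arcs takes $\beta A$ to $\beta a_{i,j}A$, and the back saddle move takes it to $\beta a_{i,j}^{-1}A$.
\end{lemm}

\begin{proof}
Cutting $\Sigma$ along a fan yields a disk. So every fan is the image of~$A$ under a homeomorphism, and a homeomorphism that preserves~$A$ is isotopic to the identity. For the same reason, a bridge is determined up to isotopy by the sides it joins.

For the second assertion we may assume $\beta=1$. After the front move, each of the two new arcs comes in radially, passes its former hole on the front side, and follows the segment to the other hole. This is~$a_{i,j}A$. The back move is the mirror image.
\end{proof}

\subsection{Spanning surfaces}

We treat braids and conjugacy classes together. In the \emph{open case}, $M$ denotes $\Sigma\times[0,1]$. In the \emph{closed case}, a braid~$\beta$ is given, and $M$ is the mapping torus obtained by identifying $(z,0)$ with $(\beta(z),1)$. The horizontal copies of~$\Sigma$ are the \emph{pages}. The part of~$\partial M$ swept out by~$\partial D$ is the \emph{outer wall}, and the parts swept out by the boundaries of the holes are the \emph{tubes}.

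\begin{defi}
A \emph{spanning surface} is a compact cooriented surface~$S$, properly embedded in~$M$ and with no closed component, such that
\begin{itemize}
\item[--] $S$ meets the outer wall in the $n$ vertical lines through the points~$\zeta^k$, and is cooriented counterclockwise there;
\item[--] in each page, $S$ meets the boundary of each hole transversally in one point;
\item[--] in the open case, $S$ meets the bottom and top pages in fans.
\end{itemize}
Its \emph{cost} is $n-\chi(S)$ in the open case, and $-\chi(S)$ in the closed case.
\end{defi}

Consider a page transverse to~$S$. Because of the coorientation, no arc of the intersection has both ends on~$\partial D$. So the arcs form a fan, and $S$ is cooriented towards their front sides. The other components of the intersection are circles. They lie in the complement of the fan, so each of them bounds a disk that avoids the fan.

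A word~$u$ determines a sequence of saddle moves from $A$ to~$uA$. Its trace is a spanning surface~$S_u$, in $\Sigma\times[0,1]$ or in the mapping torus of~$u$. It is tangent to the pages at $|u|$ saddle points only, so its cost is~$|u|$. The following converse is a standard Morse argument, compare~\cite{Ben}.

\begin{lemm} \label{L:Morse}
After a small perturbation of a spanning surface~$S$, the isotopy class of its fan changes from page to page by saddle moves only, and there are at most $\cost(S)$ such moves.
\end{lemm}

\begin{proof}
We may assume that $S$ is tangent to the pages at finitely many centres and saddles, at distinct heights. The cost of~$S$ is the number of saddles minus the number of centres. As $S$ is orientable, there are three kinds of saddles. A saddle between two different arcs is a saddle move. A saddle where a circle splits off an arc, or merges with it, does not change the isotopy class of the fan, because the circle bounds a disk avoiding the fan. Neither does a saddle that involves only circles.

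Let $p$ and $q$ be the numbers of saddles of the last two kinds, and let $c$ be the number of centres. We must prove $c\le p+q$. Form the graph whose edges are the one-parameter families of circles. It has $c+p$ vertices of degree~$1$ and $q$ vertices of degree~$3$. Arguing in each component, we may assume that it is connected. Then we have $c+p\le q+2$. We also have $p\ge1$, since $S$ has no closed component. Hence $c\le q+2-p\le q+p$.
\end{proof}

\begin{coro} \label{C:Genus}
The length $\len{\alpha^{-1}\beta}$ is the least cost of a spanning surface from $\alpha A$ to~$\beta A$. The length $\clen\beta$ is the least cost of a spanning surface in the mapping torus of~$\beta$.
\end{coro}

\begin{proof}
Words give surfaces by taking traces, and surfaces give words by Lemmas~\ref{L:Fan} and~\ref{L:Morse}. In the mapping torus, a surface whose fan at height~$0$ is $\alpha A$ has the fan $\beta\alpha A$ at height~$1$, so it corresponds to a word for $\alpha^{-1}\beta\alpha$.
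\end{proof}

\begin{rema} \label{R:Surgery}
We shall often perform surgery along a disk on a surface with no closed component. This adds~$2$ to the Euler characteristic and creates at most one closed component, which we always discard. Altogether $\chi$ does not decrease, and it increases unless the boundary of the disk already bounded a disk in the surface.
\end{rema}

\section{Disjoint surfaces and geodesic words}
\label{S:Disj}

In this section we describe the surfaces that are disjoint from~$S_u$, and we prove that they suffice to decide whether $u$ is geodesic.

\subsection{Noncrossing permutations}

Place $2n$ points $h_1,b_1,\dots,h_n,b_n$ on a circle, in this order. A permutation~$s$ of $\{1,\dots,n\}$ is \emph{noncrossing} if the $n$ chords $b_kh_{s(k)}$ are disjoint. We write $\NC_n$ for the set of these permutations; its size is the $n$th Catalan number. It contains the identity~$1$ and the cycle $\rho:k\mapsto k+1$. Permutations are composed from right to left, and we put
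\[
d(s,t)=n-(\text{number of cycles of }s^{-1}t).
\]
This is the least number of transpositions needed to go from $s$ to~$t$.

A \emph{shifted} fan, or a \emph{shifted} spanning surface, is defined as before with $\zeta^{k+1/2}$ in place of~$\zeta^k$. We identify it with an ordinary one by sliding $\zeta^{k+1/2}$ back to~$\zeta^k$. A \emph{companion} of a fan is a shifted fan disjoint from it.

Cut $\Sigma$ along a fan. On the boundary of the resulting disk, call $h_k$ the boundary of the hole reached by the $k$th arc, and call $b_k$ the point~$\zeta^{k+1/2}$. These occur in the order $h_1,b_1,\dots,h_n,b_n$. So, up to isotopy, the companions of the fan are indexed by~$\NC_n$.

\begin{defi}
For $s$ in~$\NC_n$, let $\ov s$ be the braid such that $\ov sA$ is the companion of~$A$ with index~$s$.
\end{defi}

The companion of~$\beta A$ with index~$s$ is then $\beta\,\ov sA$. Pushing a fan to its front gives the index~$1$, and pushing it to its back gives the index~$\rho$. We have $\ov1=1$ and $\ov\rho=\delta$. The braids~$\ov s$ are the simple braids of the dual structure~\cite{BKL}.

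\begin{defi}
For $x=a_{i,j}^{\pm1}$, let $\tau_x$ be the transposition~$(i\ j)$. A permutation \emph{fits}~$a_{i,j}$ if it maps $\{i,\dots,j-1\}$ onto $\{i+1,\dots,j\}$. It \emph{fits}~$a_{i,j}^{-1}$ if it maps $\{i,\dots,j-1\}$ onto itself.
\end{defi}

\begin{lemm} \label{L:Fit}
Let $s,t$ belong to~$\NC_n$.

$(i)$ The companion with index~$s$ can be drawn disjoint from the bridge of a letter~$x$ if and only if $s$ fits~$x$. In this case it is a companion of the new fan, with index~$\tau_xs$, and we have $\ov s=x\cdot\ov{\tau_xs}$.

$(ii)$ We have $\len{\ov s^{\,-1}\ov t}=d(s,t)$, and a geodesic word for this braid can be computed in time polynomial in~$n$.
\end{lemm}

\begin{proof}
$(i)$ The front bridge separates $b_i,h_{i+1},\dots,b_{j-1},h_j$ from the other points, and the back bridge separates $h_i,b_i,\dots,h_{j-1},b_{j-1}$ from the other points. This gives the criterion. The saddle move exchanges the names $h_i$ and~$h_j$, which gives the new index. The formula follows from Lemma~\ref{L:Fan}.

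$(ii)$ A saddle move changes the correspondence between arcs and holes by a transposition, so the length is at least~$d(s,t)$. Assume $s\ne t$. Among the chords of~$t$ that are not chords of~$s$, choose one that cuts off a shortest arc of the circle. The points inside that arc are matched with each other by common chords. So the two chords of~$s$ issued from the ends of the chosen chord border a common face of the chord diagram of~$s$. Since the points $h_k$ and $b_k$ alternate, a face lies in front of all its chords or behind all of them. Hence there is a saddle move inside that face which creates the chosen chord. It adds one cycle to~$s^{-1}t$, and we iterate. At each step, the letter is read from the two arcs involved and the side of the face.
\end{proof}

In particular, as $1$ fits every negative letter and $\rho$ fits every positive letter, we have
\begin{equation} \label{E:Letters}
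\ov{(i\ j)}=a_{i,j}
\quad\text{and}\quad
\ov{(i\ j)\rho}=a_{i,j}^{-1}\,\delta.
\end{equation}

\subsection{The numbers $C_u(s,t)$}

\begin{defi}
Let $u=x_1\cdots x_\ell$ be a word. Put $\tau_0=1$ and $\tau_k=\tau_{x_k}$. For $s,t$ in~$\NC_n$, we define
\begin{equation} \label{E:C}
C_u(s,t)=\min\sum_{k=0}^{\ell}d(\tau_ks_k,\,s_{k+1}),
\end{equation}
where $s_0=s$, $s_{\ell+1}=t$, and, for $1\le k\le\ell$, $s_k$ ranges over the noncrossing permutations that fit~$x_k$.
\end{defi}

For every such sequence, Lemma~\ref{L:Fit}$(i)$ gives $x_k=\ov{s_k}\cdot\ov{\tau_ks_k}^{\,-1}$, whence
\begin{equation} \label{E:Telescope}
\ov s^{\,-1}u\,\ov t=\prod_{k=0}^{\ell}\big(\ov{\tau_ks_k}^{\,-1}\,\ov{s_{k+1}}\big).
\end{equation}
By Lemma~\ref{L:Fit}$(ii)$, an optimal sequence therefore yields a word of length $C_u(s,t)$ for this braid, and we have
\begin{equation} \label{E:Upper}
\len{\ov s^{\,-1}u\,\ov t}\le C_u(s,t).
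\end{equation}

\begin{lemm} \label{L:Disjoint}
Let $T$ be a shifted spanning surface disjoint from~$S_u$. In the open case, we have $\cost(T)\ge C_u(s,t)$, where $s$ and $t$ are the indices of the bottom and top fans of~$T$. In the closed case, we have $\cost(T)\ge C_u(s,s)$ for some~$s$.
\end{lemm}

\begin{proof}
Perturb $T$ as in Lemma~\ref{L:Morse}, so that its critical heights differ from~$0$ and from those of~$S_u$. In each regular page, the fan of~$T$ is a companion of the fan of~$S_u$. By Lemma~\ref{L:Fit}$(i)$, its index~$s_k$ just below the $k$th saddle of~$S_u$ fits~$x_k$, and its index just above is~$\tau_ks_k$. Elsewhere, the index changes only at the saddle moves of~$T$, each time by a transposition. There are at most $\cost(T)$ such moves.
\end{proof}

\subsection{Characterization of geodesic words}

The next lemma is the main step. Its proof adapts the argument of~\cite{ScT, Kak}.

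\begin{lemm} \label{L:Exchange}
Let $u$ be a word and $T$ a shifted spanning surface. In the open case, assume that the bottom and top fans of~$T$ are companions of those of~$S_u$, and that $C_u(1,1)$ and $C_u(\rho,\rho)$ are at least~$|u|$. In the closed case, assume $C_u(s,s)\ge|u|$ for every~$s$.

Then there exists a shifted spanning surface that is disjoint from~$S_u$, has cost at most $\cost(T)$, and, in the open case, has the same bottom and top fans as~$T$.
\end{lemm}

\begin{proof}
Write $S$ for~$S_u$, and put $T$ in general position with respect to~$S$. The group $H_1(M)$ is generated by the boundaries of the holes and, in the closed case, a vertical circle of the outer wall. The surfaces $S$ and~$T$ have the same algebraic intersection number with each of these curves. Hence there is a locally constant integer function~$\varphi$ on $M\setminus(S\cup T)$ that increases by~$1$ when $S$ is crossed from back to front, and decreases by~$1$ when $T$ is crossed from back to front. The lines of $S$ and~$T$ alternate on the outer wall, so we may assume that $\varphi$ takes the values $0$ and~$1$ there.

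We first make the boundaries disjoint. In the closed case, $\partial S$ and $\partial T$ meet each tube in two homologous simple curves, which an isotopy of~$T$ separates. In the open case, $T$ avoids the bottom and top fans of~$S$, so $\varphi$ equals~$1$ just in front of these fans. Therefore, on each tube, the arcs of $\partial S$ and~$\partial T$ have algebraic intersection number zero, and again an isotopy near the tube separates them. In the open case, every component of $\partial S\cup\partial T$ meets the outer wall, so $\varphi$ now takes only the values $0$ and~$1$ on~$\partial M$.

Among the shifted spanning surfaces with the same boundary as~$T$, choose one of least cost and, subject to this, meeting $S$ in the least number of circles. We still call it~$T$. Assume for a contradiction that there is at least one circle.

We shall use the hypothesis on~$u$ in the following form, provided by Lemma~\ref{L:Disjoint}:
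\begin{itemize}
\item[$(*)$] Let $S'$ be a shifted spanning surface disjoint from~$S$. In the open case, assume that $\partial S'$ is obtained by pushing all of~$\partial S$ to the front, or all of it to the back. Then $\chi(S')\le\chi(S)$.
\end{itemize}

No circle of $S\cap T$ bounds a disk in~$S$. Otherwise, by Remark~\ref{R:Surgery}, surgery on~$T$ along an innermost such disk would remove a circle without increasing the cost.

No circle of $S\cap T$ bounds a disk in~$T$. Otherwise, take an innermost such disk~$E$, push $S$ off itself to the side where $E$ is attached, and perform surgery along~$E$. As $\partial E$ bounds no disk in~$S$, Remark~\ref{R:Surgery} shows that the resulting surface contradicts~$(*)$.

Around a circle of $S\cap T$, the values of~$\varphi$ in the four quadrants have the form $v-1,v,v+1,v$. Let $m$ be the largest value that occurs around a circle. If $m\le1$, the smallest such value is at most~$-1$, and we argue symmetrically, exchanging front and back and replacing $\varphi$ with $1-\varphi$. So we may assume $m\ge2$.

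Let $W$ be the closure of the set $\{\varphi\ge m\}$. Its frontier is $P\cup Q$, with $P$ a subsurface of~$S$ and $Q$ a subsurface of~$T$, and $W$ lies in front of~$P$ and behind~$Q$. At each circle, $W$ occupies at most one quadrant, and there is a circle where it occupies one. So the interiors of $P$ and~$Q$ contain no circle of $S\cap T$, and $P$ and~$Q$ are bounded by the same nonempty family of such circles. It follows that
\[
S'=(S\setminus P)\cup Q
\quad\text{and}\quad
T'=(T\setminus Q)\cup P
\]
are embedded and coherently cooriented, and that $\chi(S')+\chi(T')=\chi(S)+\chi(T)$. A closed component of $S'$ or~$T'$ is made of pieces of $S$ and~$T$ none of which is a disk. So its Euler characteristic is not positive, and discarding it does not decrease~$\chi$.

Push $S\setminus P$ slightly to the front and $P$ slightly to the back. Then $S'$ is disjoint from~$S$, and $T'$ meets $S$ in fewer circles than $T$ does. In the open case, $W$ avoids~$\partial M$, so $\partial S'$ is $\partial S$ pushed to the front, and $\partial T'=\partial T$. In the closed case, on each boundary torus, either nothing has changed or the parallel curves of $S$ and~$T$ have been exchanged, and $\partial T'$ can be slid back to~$\partial T$ without crossing~$S$.

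Now $(*)$ gives $\chi(S')\le\chi(S)$, whence $\chi(T')\ge\chi(T)$. This contradicts the choice of~$T$.
\end{proof}

\begin{prop} \label{P:Main}
Let $u$ be a word.

$(i)$ The word $u$ is geodesic if and only if $C_u(1,1)\ge|u|$ and $C_u(\rho,\rho)\ge|u|$. In this case, for all $s,t$ in~$\NC_n$, we have
\begin{equation} \label{E:Main}
\len{\ov s^{\,-1}u\,\ov t}=C_u(s,t).
\end{equation}

$(ii)$ We have $|u|=\clen u$ if and only if $C_u(s,s)\ge|u|$ holds for every $s$ in~$\NC_n$.
\end{prop}

\begin{proof}
The conditions are necessary by~\eqref{E:Upper}, since conjugation by $\ov\rho=\delta$ preserves length.

Assume the two inequalities of~$(i)$. By Corollary~\ref{C:Genus}, there is a shifted spanning surface of cost $\len{\ov s^{\,-1}u\,\ov t}$ from the companion of~$A$ with index~$s$ to the companion of~$uA$ with index~$t$. By Lemma~\ref{L:Exchange} we may take it disjoint from~$S_u$. By Lemma~\ref{L:Disjoint} its cost is then at least $C_u(s,t)$. With~\eqref{E:Upper}, this proves~\eqref{E:Main}, and the case $s=t=1$ gives $\len u\ge|u|$.

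Assume the inequalities of~$(ii)$. The same argument in the mapping torus gives $\clen u\ge C_u(s,s)\ge|u|$ for some~$s$.
\end{proof}

\begin{coro} \label{C:Quadratic}
For fixed~$n$, a word of length~$\ell$ can be transformed into an equivalent geodesic word, or into a shortest word for its conjugacy class, in $O(\ell^2)$ steps.
\end{coro}

\begin{proof}
Optimal sequences in~\eqref{E:C} are found in $O(\ell)$ steps by dynamic programming. If the criterion of Proposition~\ref{P:Main} fails, \eqref{E:Telescope} provides a shorter word. In case~$(i)$, that word represents $u$ or $\delta^{-1}u\delta$, and in the second event we shift its indices. We repeat this at most $\ell$ times.
\end{proof}

\begin{rema}
In the Cayley graph, the shorter word obtained in case~$(i)$ follows~$u$ at a distance bounded in terms of~$n$. So the dual generators have the falsification by fellow traveller property of~\cite{NeS}.
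\end{rema}

\section{Incidence matrices and growth series}
\label{S:Mat}

We now keep $n$ fixed and count. Let $s_{n,\ell}$ be the number of braids~$\beta$ in~$B_n$ with $\len\beta=\ell$, and let $g_{n,\ell}$ be the number of geodesic words of length~$\ell$.

\subsection{Profiles}

\begin{defi}
The \emph{profile} of a braid~$\beta$ is the pair $(f_\beta^+,f_\beta^-)$ of functions on~$\NC_n$ defined by
\[
f_\beta^+(t)=\len{\beta\,\ov t}-\len\beta,
\qquad
f_\beta^-(t)=\len{\beta\,\ov t\,\delta^{-1}}-\len\beta.
\]
\end{defi}

By Lemma~\ref{L:Fit}$(ii)$, the profile of the trivial braid is $P_0=(d(1,\cdot),d(\rho,\cdot))$. By the triangle inequality, all values of all profiles lie between $1-n$ and $n-1$. So there are finitely many profiles.

\begin{lemm} \label{L:Profile}
The profile of~$\beta$ determines $\len{\beta x}-\len\beta$ for every letter~$x$. If this difference is~$1$, we have
\begin{equation} \label{E:Profile}
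f_{\beta x}^\pm(t)=\min\{f_\beta^\pm(s)+d(\tau_xs,t)\ ;\ s\in\NC_n,\ s\text{ fits }x\}-1.
\end{equation}
\end{lemm}

\begin{proof}
By~\eqref{E:Letters}, the difference is $f_\beta^+(\tau_x)$ if $x$ is positive, and $f_\beta^-(\tau_x\rho)$ if $x$ is negative. Let $u$ be a geodesic word for~$\beta$. Formula~\eqref{E:Main} gives
\[
f_\beta^+(t)=C_u(1,t)-|u|
\quad\text{and}\quad
f_\beta^-(t)=C_u(\rho,t)-|u|.
\]
If the difference is~$1$, the word $ux$ is geodesic too, and the same formulas hold for it. By definition, $C_{ux}(r,t)$ is the minimum of $C_u(r,s)+d(\tau_xs,t)$ over the noncrossing~$s$ that fit~$x$. This is~\eqref{E:Profile}.
\end{proof}

When $\len{\beta x}=\len\beta+1$, we say that $x$ \emph{leads} from the profile of~$\beta$ to that of~$\beta x$. By Lemma~\ref{L:Profile}, this depends only on $x$ and on the first profile, and all profiles can be computed by starting from~$P_0$.

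\subsection{The matrices $G_n$ and $G'_n$}

\begin{defi}
For a profile~$P$, let $m(P)$ be the number of letters~$x$ with $\len{\beta x}<\len\beta$, where $\beta$ is any braid with profile~$P$. Let $G_n$ be the matrix, indexed by profiles, whose $(P,Q)$-entry is the number of letters leading from $P$ to~$Q$. Let $G'_n$ be obtained from~$G_n$ by dividing the column of~$Q$ by~$m(Q)$, for each $Q\ne P_0$.
\end{defi}

This makes sense because $m$ vanishes only at the profile of the trivial braid. For the same reason, the column of~$P_0$ is zero.

\begin{prop} \label{P:Rational}
For every~$n$, the geodesic words in the dual generators of~$B_n$ form a regular language. Moreover, we have
\[
g_{n,\ell}=\sum_Q\big(G_n^{\,\ell}\big)_{P_0,Q}
\quad\text{and}\quad
s_{n,\ell}=\sum_Q\big(G_n'^{\,\ell}\big)_{P_0,Q}.
\]
Hence the series $\sum_\ell g_{n,\ell}z^\ell$ and $\sum_\ell s_{n,\ell}z^\ell$ are rational, and they can be computed from~$n$.
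\end{prop}

\begin{proof}
By Lemma~\ref{L:Profile}, the geodesic words are the labels of the paths issued from~$P_0$ in the finite graph of profiles. This gives regularity and the first formula.

Let $s_\ell(P)$ be the number of braids with length~$\ell$ and profile~$P$. Count the pairs $(\beta,x)$ such that $\beta$ has length~$\ell$ and $\beta x$ has length $\ell+1$ and profile~$Q$. Grouping them first by~$\beta x$ and then by~$\beta$, we find
\[
m(Q)\,s_{\ell+1}(Q)=\sum_Ps_\ell(P)\,(G_n)_{P,Q}.
\]
The second formula follows by induction on~$\ell$.
\end{proof}

\subsection{Three and four strands}

For $n\le4$ there is a shorter way to the spherical series, which recovers the expressions conjectured in~\cite{Fro}. By~\cite{BKL}, every braid is uniquely $\delta^ky_1\cdots y_r$, where $k$ is an integer and $(y_1,\dots,y_r)$ is a normal sequence of simple braids other than $1$ and~$\delta$. Normality means that no generator is a left divisor of both $y_i^{-1}\delta$ and~$y_{i+1}$. For $n\le4$ and $k<0$, it is shown in~\cite{Xu, KKL} that one obtains a geodesic word by handing out the factors~$\delta^{-1}$ to the~$y_i$, one each, beginning with the longest. A factor of length~$p$ that receives~$\delta^{-1}$ becomes a negative word of length $n-1-p$.

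\begin{exam}
For $n=3$, there are $3\cdot2^{r-1}$ normal sequences with $r\ge1$ factors. As $k$ varies, a sequence with $r$ factors gives $r+1$ braids of length~$r$, and two braids of each length $r+2,r+4,\dots$ Hence
\[
\sum_\ell s_{3,\ell}z^\ell=\frac{(1+z)(1-2z^2)}{(1-z)(1-2z)^2}.
\]
\end{exam}

\begin{exam}
For $n=4$, a normal sequence with $p$ factors of length~$1$ and $q$ factors of length~$2$ contributes, as $k$ varies,
\[
\frac{1+z}{1-z}\,z^{p+q}-\frac{z+z^2}{1-z^3}\,(z^{p+2q}+z^{2p+q}).
\]
The factors correspond to the $4$ sides, $2$ diagonals, $4$ triangles and $2$ pairs of opposite sides of a square. The numbers of factors of each type that may follow a factor of each type are the rows $(2,1,0,0)$, $(2,2,0,1)$, $(3,2,2,1)$, $(4,1,2,2)$. Summing over all normal sequences gives
\[
\sum_\ell s_{4,\ell}z^\ell=\frac{1+z}{1-z}\left(\frac{1+4z-5z^2+4z^3+2z^4}{1-8z+19z^2-20z^3+10z^4}-\frac{2z}{1-5z+5z^2}\right),
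\]
whose first coefficients are $1,12,84,478,2500$.
\end{exam}

\section{Letting the number of strands vary}
\label{S:Vary}

The algorithm of Corollary~\ref{C:Quadratic} runs through~$\NC_n$, so it is exponential in~$n$. We now show that the minimum in~\eqref{E:C} is the value of a linear program of polynomial size, in which the noncrossing condition does not appear.

\subsection{Gates}

\begin{defi}
A \emph{gate} consists of a partition of $\{h_1,b_1,\dots,h_n,b_n\}$ into \emph{blocks} and a permutation~$\tau$, with the following property. When each $h_i$ is moved to the position of~$h_{\tau(i)}$, the cyclic order within each block is unchanged, and the convex hulls of the blocks are disjoint both before and after the move. A permutation~$s$ \emph{fits} the gate if $b_p$ and $h_{s(p)}$ lie in the same block for every~$p$.
\end{defi}

Given gates $\Gamma_1,\dots,\Gamma_r$ with permutations $\tau_1,\dots,\tau_r$, the \emph{gate problem} is to minimize
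\begin{equation} \label{E:Gate}
\sum_{k\in\ZZ/r\ZZ}d(\tau_ks_k,\,s_{k+1})
\end{equation}
over all sequences in which $s_k$ is noncrossing and fits~$\Gamma_k$.

Each letter~$x$ gives a gate, with permutation~$\tau_x$ and with the two blocks separated by the bridge. So $\min_sC_u(s,s)$ is the value of a gate problem. The same holds for $C_u(s,t)$: we add a last gate whose blocks are the chords of~$t$ and whose permutation is~$st^{-1}$.

\begin{defi}
The \emph{linear program} of $\Gamma_1,\dots,\Gamma_r$ has the following unknowns, for each $k$ in~$\ZZ/r\ZZ$.
\begin{itemize}
\item[--] A doubly stochastic $n\times n$ matrix~$y_k$, such that $y_k(p,i)=0$ unless $b_p$ and $h_i$ lie in the same block of~$\Gamma_k$.
\item[--] Nonnegative circulations $w_{k,1},\dots,w_{k,n}$ on the directed graph with edges $b_p\to h_i$ and $h_i\to b_p$ for all $p,i$. Their sum must equal $y_k(p,i)$ on the edge $b_p\to h_{\tau_k(i)}$, and $y_{k+1}(p,i)$ on the edge $h_i\to b_p$.
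\end{itemize}
Writing $w_{k,p}(b_p)$ for the amount of~$w_{k,p}$ that flows through~$b_p$, the program minimizes
\[
\sum_k\Big(n-\sum_pw_{k,p}(b_p)\Big).
\]
\end{defi}

There are $O(rn^3)$ variables and constraints, with coefficients $0$ and~$\pm1$.

\subsection{Singular surfaces}

For a compact oriented surface~$F$, let $\chi_-(F)$ be the sum of $\max(0,-\chi)$ over its components. We use the following form of Gabai's theorem \cite[Corollary~6.18]{Gab}.

\smallskip
\emph{Let $X$ be a compact oriented $3$-manifold whose boundary consists of tori, and let $\xi$ belong to $H_2(X,\partial X;\ZZ)$. If a map $(G,\partial G)\to(X,\partial X)$ from a compact oriented surface represents~$q\xi$, with $q\ge1$, then $\xi$ is represented by a properly embedded oriented surface~$F$ with $\chi_-(F)\le\chi_-(G)/q$.}
\smallskip

We need a version in which the boundary is prescribed.

\begin{lemm} \label{L:Gabai}
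Let $N$ be an oriented handlebody, and let $\gamma$ be a union of disjoint oriented simple closed curves in~$\partial N$, none of them null-homotopic in~$N$. Let $G$ be a compact oriented surface with no closed component. Assume that $G$ maps to~$N$ so that $\partial G\to\gamma$ is an orientation-preserving covering, of degree~$q$ over each component. Then $\gamma$ bounds an embedded oriented surface~$F$ in~$N$, with no closed component, such that $\chi(F)\ge\chi(G)/q$.
\end{lemm}

\begin{proof}
We have $q[\gamma]=0$ in the torsion-free group~$H_1(N)$, so $[\gamma]=0$. As $H_2(N)=0$, there is a unique class~$\xi$ in $H_2(N,\gamma)$ with boundary~$[\gamma]$, and $G$ represents~$q\xi$. No component of~$G$ is a disk, because $\pi_1(N)$ is torsion-free. So $\chi_-(G)=-\chi(G)$.

Let $R$ be the complement in~$\partial N$ of open annuli around the curves of~$\gamma$, and let $X$ be the double of~$N$ along~$R$. Its boundary consists of tori, each containing one curve of~$\gamma$. Gabai's theorem gives an embedded surface~$F$ in~$X$ that represents~$\xi$ and satisfies $\chi_-(F)\le-\chi(G)/q$. Cap off its trivial boundary circles with disks, innermost first, and join adjacent boundary circles of opposite orientations with annuli. This does not increase~$\chi_-$. After an isotopy and the removal of closed components, we have $\partial F=\gamma$. Since $X$ retracts onto~$N$, no component of~$F$ is a disk. Hence $\chi(F)\ge\chi(G)/q$.

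It remains to bring $F$ into~$N$. Make it transverse to~$R$, which it meets in circles, and fold $X$ onto~$N$. The two halves of~$F$ become two embedded surfaces in~$N$ with common boundary circles on~$R$. Slide the circles of one half slightly along~$R$, reconnect the halves by thin annuli, push these inside~$N$, and make the halves transverse. We obtain an immersion of~$F$ in~$N$ whose self-intersections are disjoint circles, each with two preimages.

If a preimage circle bounds a disk in~$F$, take an innermost such disk and perform surgery on the other sheet along it. This reduces the number of double circles, and $\chi$ does not decrease, by Remark~\ref{R:Surgery}. When no preimage circle bounds a disk, cut and reglue along all double circles compatibly with the orientation. The result is embedded and has the same Euler characteristic. None of the pieces is a disk, so closed components have $\chi\le0$ and may be discarded.
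\end{proof}

\begin{prop} \label{P:LP}
The gate problem and its linear program have the same value, with the convention that an infeasible problem has value~$+\infty$.
\end{prop}

\begin{proof}
Given a solution $(s_k)$ of the gate problem, let $y_k$ be the matrix of~$s_k$. At step~$k$, the edges of weight~$1$ form $n-d(\tau_ks_k,s_{k+1})$ disjoint cycles. Put each cycle into~$w_{k,p}$ for one of its vertices~$b_p$. This is a solution of the linear program with value~\eqref{E:Gate}.

Conversely, take an optimal rational solution of the linear program, with value~$v$ and common denominator~$q$. Decompose each integer circulation $qw_{k,p}$ into simple cycles. A simple cycle passes through~$b_p$ at most once, so the total number~$K$ of cycles satisfies $K\ge q(nr-v)$.

We construct a handlebody. For each $k$ in~$\ZZ/r\ZZ$, take a solid cylinder $Z_k=D\times[0,1]$, with $2n$ vertical \emph{wires} on its side, at the points $h_1,b_1,\dots,h_n,b_n$. For each block of~$\Gamma_k$, glue a thin neighbourhood of its convex hull in the top of~$Z_{k-1}$ to a thin neighbourhood of the hull of the moved block in the bottom of~$Z_k$. By the definition of a gate, these gluing disks are disjoint, and the gluing can be chosen to match the wires and the orientations. We obtain an oriented handlebody~$N$. Orient the $h$-wires upwards and the $b$-wires downwards. They form a system~$\gamma$ of closed curves in~$\partial N$. Each curve has nonzero degree for the height map from $N$ to the circle, so none is null-homotopic.

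A cycle of step~$k$ defines a loop in~$Z_k$: its edges $b\to h$ are drawn as chords in the bottom, its edges $h\to b$ are drawn as chords in the top, and they are connected by wires. Span each loop by a singular disk in~$Z_k$. The chord $b_ph_i$ in the top of~$Z_{k-1}$ and the chord $b_ph_{\tau_k(i)}$ in the bottom of~$Z_k$ are both used $qy_k(p,i)$ times, in opposite directions. If they are used, they lie in the same gluing disk and have the same ends. So we can glue the singular disks in pairs along these chords. The result is an oriented surface~$G$ mapping to~$N$, whose boundary covers~$\gamma$ with degree~$q$, and which satisfies
\[
\chi(G)=K-qnr\ge-qv.
\]

By Lemma~\ref{L:Gabai}, $\gamma$ bounds an embedded oriented surface~$F$ with no closed component and with $\chi(F)\ge-v$. Make $F$ transverse to the gluing disks. By Remark~\ref{R:Surgery}, we may remove the circles of intersection, innermost first. Then $F$ meets the gluing disks of~$\Gamma_k$ in $n$ disjoint arcs. By orientation, each of them joins a $b$-point to an $h$-point. These arcs define a noncrossing permutation~$s_k$ that fits~$\Gamma_k$.

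The part~$F_k$ of~$F$ in~$Z_k$ has no closed component, and it has $n-d(\tau_ks_k,s_{k+1})$ boundary circles. So $\chi(F_k)$ is at most that number, and we conclude
\[
v\ge-\chi(F)=\sum_k\big(n-\chi(F_k)\big)\ge\sum_kd(\tau_ks_k,s_{k+1}).\qedhere
\]
\end{proof}

\subsection{Shortest words}

\begin{prop} \label{P:Poly}
There is an algorithm that, given $n$ and a word of length~$\ell$ in the dual generators of~$B_n$, computes an equivalent geodesic word, and a shortest word for its conjugacy class, in time polynomial in $n$ and~$\ell$.
\end{prop}

\begin{proof}
Linear programs can be solved in polynomial time~\cite{Kha}. So, by Proposition~\ref{P:LP}, the value of a gate problem can be computed in polynomial time.

We can also find an optimal sequence. Suppose that a block of some gate has more than two points. Splitting off two points that are consecutive in this block gives a gate again. The chords of an optimal sequence do not cross, so one of them joins two consecutive points of the block. Hence at least one splitting leaves the value unchanged, and we find one by trying at most $2n$ candidates. After at most $nr$ such steps all blocks are pairs, and they describe an optimal sequence.

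Now we proceed as in Corollary~\ref{C:Quadratic}. We test the criterion of Proposition~\ref{P:Main}. If it fails, \eqref{E:Telescope} and Lemma~\ref{L:Fit}$(ii)$ turn an optimal sequence into a shorter word. There are at most $\ell$ rounds, and each involves a word of length at most~$\ell$.
\end{proof}

\begin{coro} \label{C:Stable}
For every braid~$\beta$ and every $m\ge1$, we have $\clen{\beta^m}=m\clen\beta$. Hence $\len{\beta^m}/m$ tends to the integer~$\clen\beta$.
\end{coro}

\begin{proof}
We may assume $\beta\ne1$. Let $u$ be a shortest word for the conjugacy class of~$\beta$. If $u^m$ is not shortest in its own class, then, by Proposition~\ref{P:Main}$(ii)$, the gate problem of~$u^m$ has value less than~$m|u|$. Average a corresponding solution of the linear program over the $m$ periods. We obtain a solution of the linear program of~$u$ with value less than~$|u|$. By Proposition~\ref{P:LP}, this contradicts Proposition~\ref{P:Main}$(ii)$ for~$u$.

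Finally, writing $\beta=\alpha u\alpha^{-1}$, we have $m|u|\le\len{\beta^m}\le m|u|+2\len\alpha$.
\end{proof}

Proposition~\ref{P:Main} can be stated in terms of simple elements only, although its proof uses surfaces. So it makes sense for every dual Garside structure.

\begin{ques}
Does Proposition~\ref{P:Main} hold for all Artin--Tits groups of spherical type?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AlN} M.~Albenque and P.~Nadeau, \emph{Growth function for a class of monoids}, Proceedings of FPSAC 2009.

\bibitem{Ben} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque \textbf{107--108} (1983) 87--161.

\bibitem{BiD} P.~Biane and P.~Dehornoy, \emph{Dual Garside structure of braids and free cumulants of products}, S\'em. Lothar. Combin. \textbf{72} (2014).

\bibitem{BiB} J.~Birman and T.~Brendle, \emph{Braids: a survey}, in: Handbook of Knot Theory, Elsevier (2005); arXiv:math/0409205.

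\bibitem{BKL} J.~Birman, K.H.~Ko and S.J.~Lee, \emph{A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. \textbf{139} (1998) 322--353.

\bibitem{Cal} D.~Calegari, \emph{Stable commutator length is rational in free groups}, J. Amer. Math. Soc. \textbf{22} (2009) 941--961.

\bibitem{Can} J.~Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata \textbf{16} (1984) 123--148.

\bibitem{Cha} R.~Charney, \emph{Geodesic automation and growth functions for Artin groups of finite type}, Math. Ann. \textbf{301} (1995) 307--324.

\bibitem{Deh} P.~Dehornoy, \emph{Combinatorics of normal sequences of braids}, J. Combin. Theory Ser.~A \textbf{114} (2007) 389--409; arXiv:math/0511114.

\bibitem{Fro} J.~Fromentin, \emph{Experiments on growth series of braid groups}, arXiv:2009.02054.

\bibitem{Gab} D.~Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. \textbf{18} (1983) 445--503.

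\bibitem{HNT} F.~Hivert, J.-C.~Novelli and J.-Y.~Thibon, \emph{Sur une conjecture de Dehornoy}, C.~R. Math. Acad. Sci. Paris \textbf{346} (2008) 375--378.

\bibitem{Kak} O.~Kakimizu, \emph{Finding disjoint incompressible spanning surfaces for a link}, Hiroshima Math.~J. \textbf{22} (1992) 225--236.

\bibitem{KKL} E.S.~Kang, K.H.~Ko and S.J.~Lee, \emph{Band-generator presentation for the $4$-braid group}, Topology Appl. \textbf{78} (1997) 39--60.

\bibitem{Kha} L.~Khachiyan, \emph{A polynomial algorithm in linear programming}, Soviet Math. Dokl. \textbf{20} (1979) 191--194.

\bibitem{NeS} W.~Neumann and M.~Shapiro, \emph{Automatic structures, rational growth, and geometrically finite hyperbolic groups}, Invent. Math. \textbf{120} (1995) 259--287.

\bibitem{PaR} M.S.~Paterson and A.A.~Razborov, \emph{The set of minimal braids is co-NP-complete}, J. Algorithms \textbf{12} (1991) 393--408.

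\bibitem{Rud} L.~Rudolph, \emph{Braided surfaces and Seifert ribbons for closed braids}, Comment. Math. Helv. \textbf{58} (1983) 1--37.

\bibitem{Sab} L.~Sabalka, \emph{Geodesics in the braid group on three strands}, arXiv:math/0311153.

\bibitem{ScT} M.~Scharlemann and A.~Thompson, \emph{Finding disjoint Seifert surfaces}, Bull. London Math. Soc. \textbf{20} (1988) 61--64.

\bibitem{Xu} P.~Xu, \emph{The genus of closed $3$-braids}, J. Knot Theory Ramifications \textbf{1} (1992) 303--326.

\end{thebibliography}

\end{document}
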